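\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[THM]{Question}

\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fr}{Fr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bone}{b_1^{(2)}}

\begin{document}
\title[Connectivity at infinity and the first $\ell^2$-Betti number]{Connectivity at infinity and the first $\ell^2$-Betti number of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that a one-ended hyperbolic group $G$ with $H^2(G;\ZZ G) = 0$
  has vanishing first $\ell^2$-Betti number.
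  This covers hyperbolic groups that are simply connected at infinity
  and hyperbolic virtual duality groups of dimension at least three.
  As a corollary, the Dodziuk--Singer conjecture holds in degree one
  for all closed negatively curved manifolds, with no pinching assumption.
  Singer's conjecture holds in every degree for closed aspherical $4$-manifolds
  with hyperbolic fundamental group, which therefore satisfy $\chi \ge |\sigma|$.
  In the other direction, we show that $H^2(G;\ZZ G)$ embeds in $H^2(G;\ell^2G)$
  whenever $G$ is finitely generated and nonamenable
  with vanishing first $\ell^2$-Betti number.
  This answers the zero-in-the-spectrum question for finite $2$-complexes.
  Our main argument turns the level sets of a function of finite energy
  into cut points of a quotient of the boundary,
  to which a theorem of Bowditch applies.
\end{abstract}
\maketitle

\paragraph{Duality groups.}
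By a theorem of Bieri and Eckmann~\cite{BieriEckmann},
a group $G$ of type $FP$ is a \emph{duality group of dimension $n$}
exactly when $H^i(G;\ZZ G)$ is zero for $i \ne n$ and torsion free for $i = n$.
A \emph{virtual duality group} is one with such a subgroup of finite index.
The groups $H^i(G;\ZZ G)$ describe the topology of $G$ at infinity.
An infinite, finitely generated group is one ended if and only if $H^1(G;\ZZ G) = 0$,
and a finitely presented group that is simply connected at infinity
also has $H^2(G;\ZZ G) = 0$; see~\cite{Geoghegan,Mihalik}.

These two degrees are the subject of Lyman's work~\cite{Lyman}
on $\out(F)$, for $F$ a free product of finite and cyclic groups.
That paper counts the ends of $\out(F)$, proves semistability at each end,
and applies the results to decide virtual duality in dimension two.
Here we ask what vanishing in these two degrees says about a group.

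\begin{question}\label{mainquestion}
  Let $G$ be a one-ended, finitely presented group with $H^2(G;\ZZ G) = 0$,
  for example a finitely presented virtual duality group of dimension at least three.
  Must the first $\ell^2$-Betti number $\bone(G)$ vanish?
\end{question}

Free groups and surface groups show that neither cohomological hypothesis can be dropped.
For fundamental groups of closed aspherical manifolds,
\Cref{mainquestion} is the first case of a conjecture of Singer, recalled below.
Our main result answers it for hyperbolic groups.

\begin{THM}\label{maintheorem}
  Let $G$ be a one-ended hyperbolic group.
  If $H^2(G;\ZZ G) = 0$, then $\bone(G) = 0$.
  In particular $\bone(G) = 0$ if $G$ is simply connected at infinity,
  or is a virtual duality group of dimension at least three.
\end{THM}

\paragraph{The first $\ell^2$-Betti number.}
Let $G$ be an infinite group with a finite symmetric generating set $S$.
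The \emph{energy} of a function $u\colon G \to \RR$ is
\[
  \mathcal{E}(u) = \sum_{x \in G}\sum_{s \in S} |u(xs) - u(x)|^2,
\]
and $u$ is a \emph{Dirichlet function} if its energy is finite.
We have $\bone(G) = 0$ if and only if every Dirichlet function
is a limit of finitely supported functions in the seminorm $\mathcal{E}^{1/2}$;
see~\cite{BekkaValette}.
The hyperbolic plane carries many Dirichlet functions that vary at infinity,
while hyperbolic $3$-space carries none.
\Cref{maintheorem} says that, in the presence of a cocompact group,
the topology of the boundary is enough to explain the second fact.

\paragraph{The Singer conjecture.}
Singer's conjecture predicts that the $\ell^2$-Betti numbers
of the universal cover of a closed aspherical $n$-manifold
vanish outside degree $n/2$.
It was first posed for negative curvature,
where Dodziuk and Singer further predicted
that the middle $\ell^2$-Betti number is positive when $n$ is even;
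see~\cite{Dodziuk} and~\cite[Chapter 11]{Lueck}.

\begin{COR}\label{singer}
  Let $M$ be a closed aspherical manifold of dimension $n \ge 3$
  with hyperbolic fundamental group,
  for example a closed manifold of negative sectional curvature.
  \begin{enumerate}
    \item We have $\bone(\widetilde M) = b_{n-1}^{(2)}(\widetilde M) = 0$.
    \item If $n = 4$, then Singer's conjecture holds for $M$,
      so $\chi(M) = b_2^{(2)}(\widetilde M) \ge 0$.
      If $M$ is oriented, with signature $\sigma(M)$, then $\chi(M) \ge |\sigma(M)|$.
    \item If $n = 4$ and $M$ is negatively curved, then $b_2^{(2)}(\widetilde M) > 0$.
  \end{enumerate}
\end{COR}

The earlier vanishing theorems known to us need more structure.
They assume pinched curvature (Donnelly--Xavier~\cite{DonnellyXavier}, Jost--Xin~\cite{JostXin}),
a K\"ahler metric (Gromov~\cite{GromovKaehler}),
local symmetry (see~\cite[Chapter 5]{Lueck}),
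geometrization in dimension three (Lott--L\"uck~\cite{LottLueck}),
or a reflection group or hierarchy (Davis--Okun~\cite{DavisOkun}, Okun--Schreve~\cite{OkunSchreve}).
Negative curvature by itself cannot suffice:
Anderson~\cite{Anderson} constructed complete, simply connected, negatively curved manifolds
with $L^2$ harmonic forms away from the middle degree.
A proof therefore has to use the deck group.

Combining \Cref{maintheorem} with theorems of Agol and Kielak gives another application.

\begin{COR}\label{fibering}
  Let $G$ be a one-ended hyperbolic group with $H^2(G;\ZZ G) = 0$
  that acts properly and cocompactly on a CAT(0) cube complex.
  Then a finite-index subgroup of $G$ maps onto $\ZZ$ with finitely generated kernel.
\end{COR}

\paragraph{A partial converse.}
The converse of \Cref{maintheorem} is false,
as one sees from hyperbolic free-by-cyclic groups.
However, when $\bone(G)$ vanishes, $H^2(G;\ZZ G)$ is visible in unreduced $\ell^2$-cohomology.
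This needs no hyperbolicity.

\begin{THM}\label{converse}
  Let $G$ be a finitely generated, nonamenable group with $\bone(G) = 0$.
  The natural map $H^2(G;\ZZ G) \to H^2(G;\ell^2G)$ is injective.
\end{THM}

Lott~\cite{Lott} asked whether zero always lies in the spectrum of the Laplacian,
in some degree, on a universal cover.
Farber and Weinberger~\cite{FarberWeinberger} showed that it need not,
by constructing a finite $3$-complex for which it fails.
Their dimension is the least possible.

\begin{COR}\label{spectrum}
  If $K$ is a finite connected $2$-complex,
  then zero lies in the spectrum of the combinatorial Laplacian
  on the $\ell^2$-cochains of $\widetilde K$ in degree $0$, $1$ or $2$.
\end{COR}

\paragraph{The case of a hyperbolic group.}
Let us outline the proof of \Cref{maintheorem}.
Suppose $f$ is a Dirichlet function with no limit at infinity.
Its values on the sphere of radius $m$ define a function $f_m$ on the boundary $Z$ of $G$.
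When $H^2(G;\ZZ G) = 0$, a level set of $f_m$ that separates two points of $Z$
has a \emph{connected} subset that already does so.
The product of two square-summable gradients is summable,
so any other Dirichlet function is almost constant
on the connected pieces of a typical level set.
Letting $m$ tend to infinity, we find uncountably many disjoint continua separating $Z$,
on each of which every translate of $f$ is constant.
Collapsing these leads to a convergence action of $G$ on a dendrite.
By work of Bowditch, $G$ then splits over a two-ended subgroup,
and this is incompatible with $H^2(G;\ZZ G) = 0$.

The difficulty is that the functions $f_m$ need not converge to a continuous function,
so their level sets could a priori fill out all of $Z$ in the limit.
We get around this with a capacity estimate for continua, \Cref{capacity}.

The study of $\ell^p$-cohomology through functions on the boundary
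goes back to Pansu and Gromov; see Bourdon--Pajot~\cite{BourdonPajot}.
The closest work to ours is that of Bourdon and Kleiner~\cite{BourdonKleiner}.
They identify points of $Z$ that are not distinguished by \emph{continuous} $\ell^p$-classes,
and study invariant equivalence relations with connected classes.
Our equivalence relation is a variant of theirs that does not require continuity.
The estimates in \Cref{vanishingsection} are in the tradition of
the length--area method and of Cannon's combinatorial modulus~\cite{Cannon}.

We do not settle \Cref{mainquestion} beyond hyperbolic groups.
In particular our argument does not reach general nonpositively curved manifolds.

\section{The Boundary \texorpdfstring{$Z$}{Z}}\label{boundarysection}
In this section and the next, $G$ is a one-ended hyperbolic group
with a finite symmetric generating set $S$.
We write $\rho$ for the word metric, $|x| = \rho(1,x)$, and $Z$ for the Gromov boundary.
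See~\cite[Chapter III.H]{BridsonHaefliger} for background on hyperbolic groups
and~\cite{Nadler} for continua.

A \emph{continuum} is a nonempty, compact, connected, metrizable space.
It is \emph{nondegenerate} if it is not a point.
Every sequence of subcontinua of $Z$ has a subsequence
converging to a subcontinuum in the Hausdorff metric.
In a locally connected continuum,
components of open sets are open and arcwise connected.
A closed subset $L$ \emph{separates} $p$ from $q$
if these points lie in different components of the complement of $L$.
A continuum is a \emph{dendrite} if and only if
any two of its points are separated by a third~\cite[Theorem 10.2]{Nadler}.

An action of $G$ on a compact metrizable space $Y$ is a \emph{convergence action}
if every sequence of distinct elements has a subsequence $\gamma_j$
for which there are points $y_\pm$ with $\gamma_j \to y_+$
uniformly on compact subsets of $Y - \{y_-\}$.
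It is \emph{minimal} if every orbit is dense.
The action on $Z$ has both properties,
and both pass to equivariant quotients.
We will use the following results.

\begin{thm}\label{citedfacts}
  Let $G$ be a one-ended hyperbolic group with boundary $Z$.
  \begin{enumerate}
    \item \textup{(Bestvina--Mess~\cite{BestvinaMess}, Bowditch~\cite{BowditchTreelike},
      Swarup~\cite{Swarup})}
      The space $Z$ is a nondegenerate, locally connected continuum,
      and no single point disconnects it.
    \item \textup{(Bestvina--Mess~\cite{BestvinaMess})}
      We have $H^2(G;\ZZ G) \cong \check H^1(Z;\ZZ)$.
    \item \textup{(Bowditch~\cite{BowditchTreelike}; see also Levitt~\cite{Levitt})}
      If $G$ has a minimal convergence action on a nondegenerate dendrite,
      then $G$ splits nontrivially over a two-ended subgroup.
    \item \textup{(Bowditch~\cite{BowditchCut})}
      If $G$ splits nontrivially over a two-ended subgroup,
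      then some pair of points disconnects $Z$.
  \end{enumerate}
\end{thm}

Bowditch proves item 3 for one-ended, finitely presented groups
with no infinite torsion subgroup, a class that contains our $G$.

\paragraph{Rays.}
Fix a visual metric $d$ on $Z$,
and for each $\xi \in Z$ choose a geodesic ray $r_\xi$ from $1$ to $\xi$.
There are constants $0 < \lambda < 1$ and $A, R \ge 1$ with the following properties.
\begin{enumerate}
  \item[(R1)] If $d(\xi,\eta) \le \lambda^n$, then $\rho(r_\xi(n), r_\eta(n)) \le R$.
  \item[(R2)] If $r_\xi(n) = r_\eta(n)$, then $d(\xi,\eta) \le A\lambda^n$.
  \item[(R3)] Every element of $G$ is within $R$ of some $r_\xi(n)$.
  \item[(R4)] For each $\gamma \in G$, the distance $\rho(\gamma^{-1}r_{\gamma\xi}(n), r_\xi(n))$
    is bounded independently of $\xi$ and $n$.
\end{enumerate}
The first two hold because $d(\xi,\eta)$ is comparable to
$\lambda$ raised to the Gromov product of $\xi$ and $\eta$.
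The third holds because every element lies on a bi-infinite geodesic
and ideal triangles are thin.
The fourth is the fellow traveling of asymptotic rays.

\paragraph{Separation.}
The hypothesis on $H^2(G;\ZZ G)$ enters only through
the second part of the following classical lemma.
We write $\fr$ for the frontier of a subset of $Z$.

\begin{lem}\label{separation}
  \leavevmode
  \begin{enumerate}
    \item Suppose the continua $C_j \subset Z$ separate $p_j$ from $q_j$,
      and that $C_j \to C$, $p_j \to p$ and $q_j \to q$ with $p,q \notin C$.
      Then $C$ separates $p$ from $q$. In particular $C$ is nondegenerate.
    \item Suppose $H^2(G;\ZZ G) = 0$.
      If a closed set $L \subset Z$ separates $p$ from $q$,
      then $L$ contains a continuum that separates $p$ from $q$.
  \end{enumerate}
\end{lem}

\begin{proof}
  If $C$ does not separate $p$ from $q$, join them by a path in $Z - C$.
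  This path has a connected open neighborhood whose closure misses $C$.
  For large $j$ the neighborhood contains $p_j$ and $q_j$ and misses $C_j$,
  a contradiction.
  That $C$ is nondegenerate now follows from \Cref{citedfacts}(1).

  For item 2, let $U$ be the component of $Z - L$ containing $p$,
  and let $V$ be the component of $Z - \overline U$ containing $q$.
  Then $\fr V \subset \overline U - U \subset L$, and $\fr V$ separates $p$ from $q$.
  The closed set $Z - V$ is connected,
  since it is the union of $\overline U$ with the other components of $Z - \overline U$,
  each of which has a point of $\overline U$ in its closure.
  Thus $Z$ is the union of the continua $\overline V$ and $Z - V$,
  which intersect in $\fr V$.
  By \Cref{citedfacts}(2) we have $\check H^1(Z;\ZZ) = 0$,
  so the Mayer--Vietoris sequence shows that $\fr V$ is connected.
\end{proof}

\paragraph{Dendrites.}
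The next construction is also standard; compare~\cite{BowditchTreelike}.

\begin{lem}\label{dendrite}
  Let $Y$ be a locally connected continuum in which
  some two points are separated by each of uncountably many points.
  Then $Y$ has a quotient which is a nondegenerate dendrite
  and to which every homeomorphism of $Y$ descends.
\end{lem}

\begin{proof}
  Let $\Sigma(p,q)$ be the set of points separating $p$ from $q$,
  and write $p \approx q$ if $\Sigma(p,q)$ is at most countable.
  Since $\Sigma(p,r) \subset \Sigma(p,q) \cup \{q\} \cup \Sigma(q,r)$,
  this is an equivalence relation.
  It is preserved by homeomorphisms and has more than one class.
  If $J$ is an arc from $p$ to $q$, then $\Sigma(p,q) \subset J$.
  By considering subarcs of $J$ that avoid $z$, we see the following.
  \begin{enumerate}
    \item[(a)] If $z \in \Sigma(p,q)$ lies strictly between the points $s$ and $t$ of $J$,
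      then $z \in \Sigma(s,t)$.
    \item[(b)] If $s \in J$ and $z \in \Sigma(p,s)$, then $z \in \Sigma(p,q)$.
  \end{enumerate}

  Suppose $p \not\approx q$.
  Choose $s$ and $t$ in $\Sigma(p,q)$, in this order along $J$,
  so that each of the three subarcs they determine
  contains uncountably many points of $\Sigma(p,q)$.
  Let $U$ be the component of $Y - \{s\}$ containing $p$,
  and $V$ the component of $Y - \{t\}$ containing $q$.
  A point $z \in \Sigma(p,q)$ between $s$ and $t$ is not in $U$,
  since the subarc from $z$ to $q$ avoids $s$.
  Likewise $z \notin V$.
  So $z$ separates every point of $U$ from every point of $V$,
  and the open set $U \times V$ consists of inequivalent pairs.
  Hence $\approx$ is closed, and $D = Y/{\approx}$ is a nondegenerate continuum.

  Let $W = Y - (U \cup \{s\})$, an open set containing $q$.
  If $p' \in U$ and $q' \in W$, an arc from $p'$ to $q'$ passes through $s$,
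  so $\Sigma(p',s) \subset \Sigma(p',q')$ by (b).
  Therefore $p' \approx q'$ implies $p' \approx s$,
  and every class other than that of $s$ lies in $U$ or in $W$.
  By (a) we have $p \not\approx s$ and $s \not\approx q$.
  So the class of $s$ separates the classes of $p$ and $q$ in $D$,
  and $D$ is a dendrite.
\end{proof}

\paragraph{Dirichlet functions.}
If $\Gamma$ is finitely generated and nonamenable, there is a constant $\kappa$
such that $\|h\|_2^2 \le \kappa\,\mathcal{E}(h)$ for all finitely supported $h$.
It follows that $\bone(\Gamma) = 0$ if and only if
every Dirichlet function is the sum of a constant and an element of $\ell^2\Gamma$.
One-ended hyperbolic groups are nonamenable.

\begin{lem}\label{reduction}
  If every bounded Dirichlet function on $G$ has a limit at infinity, then $\bone(G) = 0$.
\end{lem}

\begin{proof}
  Suppose first that $h$ is a Dirichlet function tending to zero.
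  The function $\operatorname{sign}(h)\max\{|h| - \varepsilon, 0\}$
  is finitely supported and has energy at most $\mathcal{E}(h)$.
  Letting $\varepsilon \to 0$ gives $\|h\|_2^2 \le \kappa\,\mathcal{E}(h)$.

  Now let $u$ be any Dirichlet function and let $u^T$ be its truncation to $[-T,T]$.
  This has a limit $c_T$, so $\|u^T - c_T\|_2^2 \le \kappa\,\mathcal{E}(u)$.
  Evaluating at the identity shows that $c_T$ stays bounded as $T \to \infty$.
  If $c$ is a limit point, then $u - c \in \ell^2G$ by Fatou's lemma.
\end{proof}

\section{Vanishing in Degree One}\label{vanishingsection}
In this section we prove \Cref{maintheorem} and its corollaries.
Nearly all of the work goes into the following statement.

\begin{lem}\label{mainlemma}
  Suppose that $H^2(G;\ZZ G) = 0$
  and that $G$ has a bounded Dirichlet function $f$ with no limit at infinity.
  Then there is a closed, $G$-invariant equivalence relation $\sim$ on $Z$
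  such that some two points of $Z/{\sim}$ are separated by each of uncountably many points.
\end{lem}

We first explain how the main results follow from it.

\begin{proof}[Proof of \Cref{maintheorem}]
  Suppose $\bone(G) \ne 0$.
  By \Cref{reduction}, there is a function $f$ as in \Cref{mainlemma}.
  The quotient $Z/{\sim}$ is a locally connected continuum,
  so by \Cref{dendrite} it has a $G$-equivariant quotient which is a nondegenerate dendrite.
  The action on this dendrite is a minimal convergence action.
  By items 3 and 4 of \Cref{citedfacts}, some pair of points disconnects $Z$.
  By \Cref{separation}(2), one of these two points already disconnects $Z$.
  This contradicts \Cref{citedfacts}(1).
\end{proof}

\begin{proof}[Proof of \Cref{singer}]
  The group $\pi_1(M)$ is a duality group of dimension $n \ge 3$,
  so $\bone(\widetilde M) = 0$ by \Cref{maintheorem}.
  Item 1 follows by $\ell^2$-Poincar\'e duality.
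  Since $\pi_1(M)$ is infinite, the $\ell^2$-Betti numbers in degrees $0$ and $n$ also vanish.
  For $n = 4$ only $b_2^{(2)}$ remains,
  and it equals $\chi(M)$ by the $\ell^2$-Euler--Poincar\'e formula~\cite[Chapter 1]{Lueck}.
  The signature of $M$ equals the $\ell^2$-signature of $\widetilde M$,
  by Atiyah~\cite{Atiyah} in the smooth case and L\"uck--Schick~\cite{LueckSchick} in general.
  The latter is at most $b_2^{(2)}(\widetilde M)$ in absolute value.
  Finally, a closed negatively curved $4$-manifold has $\chi(M) > 0$
  by the theorem of Milnor recorded in~\cite{Chern}.
\end{proof}

\begin{proof}[Proof of \Cref{fibering}]
  By Agol~\cite{Agol}, the group $G$ is virtually special, hence virtually RFRS.
  Kielak~\cite{Kielak} proved that an infinite, finitely generated, virtually RFRS group
  virtually maps onto $\ZZ$ with finitely generated kernel
  if and only if its first $\ell^2$-Betti number vanishes.
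\end{proof}

We turn to \Cref{mainlemma}.
Given a Dirichlet function $u$, define
\begin{gather*}
  u_n(\xi) = u(r_\xi(n)), \qquad
  D_u(x) = \max_{\rho(x,y) \le R} |u(y) - u(x)|, \\
  \tau_k(u) = \Big(\sum_{|x| \ge k} D_u(x)^2\Big)^{1/2}.
\end{gather*}
Balls of radius $R$ have bounded size, so $D_u \in \ell^2G$
and $\tau_k(u)$ decreases to zero.
The functions $u_n\colon Z \to \RR$ are not continuous, but (R1) gives
\begin{equation}\label{closepoints}
  |u_n(\xi) - u_n(\eta)| \le D_u(r_\xi(n)) \le \tau_n(u)
  \quad\text{whenever } d(\xi,\eta) \le \lambda^n.
\end{equation}

\paragraph{Continua have positive capacity.}
Along a single ray, a Dirichlet function may drift arbitrarily far.
It cannot do so along all of the rays to a continuum,
because these rays spread out exponentially.

\begin{lem}\label{capacity}
  There is a constant $B$ with the following property.
  Let $u$ be a Dirichlet function and let $m \ge k \ge 0$.
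  Let $\Lambda \subset Z$ be a continuum with $\diam\Lambda \ge 2\lambda^k$,
  and suppose $d(\xi,\Lambda) \le \lambda^k$.
  Then some $\eta \in \Lambda$ satisfies
  \[
    |u_m(\eta) - u_k(\xi)| \le B\,\tau_k(u).
  \]
\end{lem}

\begin{proof}
  Choose $\zeta \in \Lambda$ with $d(\xi,\zeta) \le \lambda^k$,
  and let $N = \lceil \lambda^{k-m} \rceil$.
  Some point of $\Lambda$ is at distance at least $\lambda^k$ from $\zeta$.
  Since $\Lambda$ is connected, there are points $\eta_1,\ldots,\eta_N \in \Lambda$
  with $d(\zeta,\eta_j) = j\lambda^k/N$.
  For $k \le n \le m$, define a probability measure on the sphere of radius $n$ in $G$ by
  \[
    w_n(x) = \frac{1}{N}\,\#\{ j : r_{\eta_j}(n) = x \}.
  \]
  If $r_{\eta_i}(n) = r_{\eta_j}(n)$,
  then (R2) gives $|i-j|\lambda^k/N \le d(\eta_i,\eta_j) \le A\lambda^n$.
  Therefore
  \[
    w_n(x) \le A\lambda^{n-k} + 1/N \le (A+1)\lambda^{n-k},
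  \]
  and so $\sum_x w_n(x)^2 \le (A+1)\lambda^{n-k}$.
  We have $|u_{n+1}(\eta) - u_n(\eta)| \le D_u(r_\eta(n))$ for every $\eta$,
  so the Cauchy--Schwarz inequality yields
  \[
    \frac{1}{N}\sum_{j=1}^N |u_m(\eta_j) - u_k(\eta_j)|
    \le \sum_{n=k}^{m-1}\sum_{|x| = n} w_n(x)D_u(x)
    \le \frac{\sqrt{A+1}}{1 - \sqrt\lambda}\,\tau_k(u).
  \]
  Let $\eta$ be one of the $\eta_j$ whose term on the left is at most the average.
  Two applications of \eqref{closepoints} give $|u_k(\eta) - u_k(\xi)| \le 2\tau_k(u)$.
  So we may take $B = 2 + \sqrt{A+1}/(1 - \sqrt\lambda)$.
\end{proof}

The bound does not depend on $m$, which allows us to pass to limits.

\begin{cor}\label{limits}
  Let $u$ be a Dirichlet function and let $I \subset \RR$ be a point or a closed ray.
  Suppose the continua $\Lambda_j$ converge to a nondegenerate continuum $\Lambda$,
  that $m_j \to \infty$, and that
  $\sup_{\eta \in \Lambda_j} \dist(u_{m_j}(\eta), I) \to 0$.
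  Then $\sup_{\xi \in \Lambda}\dist(u_k(\xi), I) \to 0$ as $k \to \infty$.
\end{cor}

\begin{proof}
  Fix $\xi \in \Lambda$ and $k$ with $2\lambda^k < \diam\Lambda$.
  For large $j$, \Cref{capacity} applies to $\Lambda_j$, $\xi$ and $m_j$.
  Letting $j \to \infty$ gives $\dist(u_k(\xi), I) \le B\,\tau_k(u)$.
\end{proof}

\paragraph{Flat continua.}
From now on we assume the hypotheses of \Cref{mainlemma}.
The \emph{translates} of $f$ are the functions $x \mapsto f(\gamma^{-1}x)$ for $\gamma \in G$.
They form a countable family of bounded Dirichlet functions.
Call a nondegenerate continuum $\Lambda \subset Z$ \emph{flat}
if, for every translate $u$ of $f$,
the functions $u_n$ converge uniformly on $\Lambda$ to a constant.
The constant obtained for $u = f$ is the \emph{level} of $\Lambda$.
Write $\xi \sim \eta$ if $\xi = \eta$ or some flat continuum contains both points.

\begin{lem}\label{flat}
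  \leavevmode
  \begin{enumerate}
    \item Suppose the continua $\Lambda_j$ converge to a nondegenerate continuum $\Lambda$.
      Suppose that for each translate $u$ of $f$ there are $m_j \to \infty$
      such that $\diam u_{m_j}(\Lambda_j) \to 0$.
      Then $\Lambda$ is flat.
    \item The relation $\sim$ is a closed, $G$-invariant equivalence relation
      with connected classes.
  \end{enumerate}
\end{lem}

\begin{proof}
  Fix a translate $u$.
  Since $u$ is bounded, the sets $u_{m_j}(\Lambda_j)$
  converge along a subsequence to a point $c$.
  Item 1 follows from \Cref{limits} with $I = \{c\}$.

  The union of two flat continua that meet is flat,
  so $\sim$ is an equivalence relation.
  Each class is a point or a union of continua with a common point,
  and so is connected.

  Let $\Lambda$ be flat and let $\gamma \in G$.
  Given a translate $u$, the function $v(x) = u(\gamma x)$ is another translate,
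  and $u_n(\gamma\xi) = v(\gamma^{-1}r_{\gamma\xi}(n))$.
  By (R4) and the fact that $D_v$ tends to zero at infinity,
  $u_n(\gamma\xi) - v_n(\xi) \to 0$ uniformly in $\xi$.
  So $\gamma\Lambda$ is flat, and $\sim$ is invariant.

  Finally, suppose $\xi_j \sim \eta_j$, where $\xi_j \to \xi$ and $\eta_j \to \eta \ne \xi$.
  For large $j$ there is a flat continuum $\Lambda_j$ containing $\xi_j$ and $\eta_j$.
  After passing to a subsequence,
  $\Lambda_j$ converges to a continuum $\Lambda$ containing $\xi$ and $\eta$.
  For each translate $u$ we may choose $m_j \ge j$ with $\diam u_{m_j}(\Lambda_j) \le 1/j$.
  By item 1, $\Lambda$ is flat, so $\xi \sim \eta$.
\end{proof}

\paragraph{Finding continua to separate.}
Choose numbers $a_0$ and $a_1$ with
\[
  \liminf_{x \to \infty} f(x) < a_0 < a_1 < \limsup_{x \to \infty} f(x).
\]
A level set of $f_m$ might separate two given points merely by
enclosing one of them in a very small set.
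To rule this out, we will separate continua of definite size instead.

\begin{lem}\label{plates}
  For $m$ in an infinite set of positive integers,
  there are continua $P_m$ and $Q_m$ in $Z$
  with $f_m \le a_0$ on $P_m$ and $f_m \ge a_1$ on $Q_m$,
  which converge as $m \to \infty$ to nondegenerate continua $P$ and $Q$.
\end{lem}

\begin{proof}
  Write $\tau_k = \tau_k(f)$.
  By (R3), there are $k_j \to \infty$ and $\xi_j \in Z$
  with $f_{k_j}(\xi_j) \to \liminf f$.
  So we may fix $k$ and $\xi$ such that
  \[
    f_k(\xi) + (B+1)\tau_k < a_0 \quad\text{and}\quad 6\lambda^k < \diam Z.
  \]
  Choose $\xi^*$ with $d(\xi,\xi^*) > 3\lambda^k$, and put
  \[
    N_1 = \{\eta : d(\xi,\eta) \le \lambda^k\}, \qquad
    N_2 = \{\eta : d(\xi,\eta) \ge 3\lambda^k\}.
  \]

  Let $m \ge k$ and let $E$ be the closure of $\{f_m > a_0\}$.
  By \eqref{closepoints} we have $f_m \ge a_0 - \tau_k$ on $E$.
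  No continuum in $E$ meets both $N_1$ and $N_2$.
  Indeed, by \Cref{capacity} such a continuum would contain a point $\eta$ with
  $f_m(\eta) \le f_k(\xi) + B\tau_k < a_0 - \tau_k$.
  By the cut wire theorem~\cite[Theorem 5.2]{Nadler},
  $E$ is therefore a disjoint union of closed sets $E_1$ and $E_2$ with $E \cap N_i \subset E_i$.
  The closed sets $N_1 \cup E_1$ and $N_2 \cup E_2$ are disjoint.
  Choose an open set $O$ containing the first whose closure misses the second.
  Then $\fr O$ separates $\xi$ from $\xi^*$ and misses $E \cup N_1 \cup N_2$.
  By \Cref{separation}(2), it contains a continuum $P_m$ separating $\xi$ from $\xi^*$.
  Since $P_m$ misses $E$, we have $f_m \le a_0$ on $P_m$.

  Any limit $P$ of a subsequence of the $P_m$
  lies in $\{\eta : \lambda^k \le d(\xi,\eta) \le 3\lambda^k\}$,
  so it contains neither $\xi$ nor $\xi^*$.
  By \Cref{separation}(1) it is nondegenerate.
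  The same argument applied to $-f$ produces $Q_m$ for all large $m$.
  We finish by passing to a subsequence along which both sequences converge.
\end{proof}

Applying \Cref{limits} to these continua, we obtain
\begin{equation}\label{platelevels}
  \limsup_{n \to \infty} f_n \le a_0 \ \text{ on } P
  \qquad\text{and}\qquad
  \liminf_{n \to \infty} f_n \ge a_1 \ \text{ on } Q.
\end{equation}

\paragraph{Typical level sets.}
For $a \in \RR$, let $L_m(a) = \fr\{f_m > a\}$.
Each $\zeta \in L_m(a)$ lies within $\lambda^m$ of a point where $f_m > a$
and of a point where $f_m \le a$.
So \eqref{closepoints} gives
\begin{equation}\label{nearlevel}
  |f_m(\zeta) - a| \le D_f(r_\zeta(m)) \le \tau_m(f) \quad\text{for } \zeta \in L_m(a).
\end{equation}
The next lemma is the step that singles out the exponent $2$.

\begin{lem}\label{typical}
  Almost every $a \in \RR$ has the following property.
  If $u$ is a translate of $f$,
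  then the supremum of $\diam u_m(C)$ over all continua $C \subset L_m(a)$
  tends to zero as $m \to \infty$.
\end{lem}

\begin{proof}
  Fix a translate $u$, and define
  \[
    X_m(a) = \{x \in G : |x| = m,\ |f(x) - a| \le D_f(x)\},
    \qquad
    V_m(a) = \sum_{x \in X_m(a)} D_u(x).
  \]
  Let $\xi$ and $\eta$ be points of a continuum $C \subset L_m(a)$.
  They are joined by a finite chain of points $\zeta_i$ of $C$
  in which consecutive points are at distance at most $\lambda^m$.
  The elements $r_{\zeta_i}(m)$ belong to $X_m(a)$ by \eqref{nearlevel},
  and consecutive ones are at distance at most $R$ by (R1).
  After erasing loops from this sequence of elements,
  we may assume that none is repeated.
  It follows that $|u_m(\xi) - u_m(\eta)| \le V_m(a)$.

  A given $x$ belongs to $X_{|x|}(a)$ for an interval of values of $a$ of length $2D_f(x)$.
  Therefore
  \[
    \int_\RR \sum_{m \ge 0} V_m(a)\,da
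    = 2\sum_{x \in G} D_f(x)D_u(x)
    \le 2\|D_f\|_2\|D_u\|_2 < \infty.
  \]
  So $V_m(a) \to 0$ for almost every $a$.
  As there are only countably many translates, the lemma follows.
\end{proof}

\paragraph{Finding cut points: the proof of \Cref{mainlemma}.}
Let $\sim$ be the relation of \Cref{flat},
and let $m$ range over the infinite set given by \Cref{plates}.
Fix $a \in (a_0,a_1)$ with the property in \Cref{typical}.

By \eqref{nearlevel}, for large $m$ the set $L_m(a)$ misses $P_m$ and $Q_m$.
Since $f_m < a$ on $P_m$ and $f_m > a$ on $Q_m$,
the set $L_m(a)$ separates a point of $P_m$ from a point of $Q_m$.
By \Cref{separation}(2), so does a continuum $C_m \subset L_m(a)$.
Because $P_m$ and $Q_m$ are connected and miss $C_m$,
the continuum $C_m$ separates every point of $P_m$ from every point of $Q_m$.
Pass to a subsequence, depending on $a$,
along which $C_m$ converges to a continuum $C(a)$.

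We claim that $C(a)$ is nondegenerate.
If it were a point, then since $P$ and $Q$ are nondegenerate,
each would contain a point outside of $C(a)$.
These points are limits of points of $P_m$ and $Q_m$ respectively,
which contradicts \Cref{separation}(1).

By \Cref{typical} and \Cref{flat}(1), the continuum $C(a)$ is flat.
By \eqref{nearlevel} and \Cref{limits}, its level is $a$.
Let $K(a)$ be the class of $\sim$ containing $C(a)$.
Every point of $K(a)$ lies in a flat continuum that meets $C(a)$,
so $f_n \to a$ at every point of $K(a)$.
Hence distinct values of $a$ give distinct classes,
and by \eqref{platelevels} the class $K(a)$ misses $P \cup Q$.

Fix $p \in P$ and $q \in Q$, independently of $a$.
By \Cref{separation}(1), the continuum $C(a)$ separates $p$ from $q$.
So $Z - C(a)$ is a disjoint union of open sets $U \ni p$ and $V \ni q$.
Every class other than $K(a)$ is connected and misses $C(a)$,
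so it lies in $U$ or in $V$.
The class $K(a)$ is closed,
so $U - K(a)$ and $V - K(a)$ are open sets that are unions of classes.
Their images show that, in $Z/{\sim}$,
the point $K(a)$ separates the class of $p$ from the class of $q$.
This holds for almost every $a \in (a_0,a_1)$,
which proves \Cref{mainlemma}. \qed

\section{Injectivity in Degree Two}\label{conversesection}
In this section we prove \Cref{converse} and \Cref{spectrum}.
The group $G$ is no longer assumed to be hyperbolic.
It acts on functions by $(g\theta)(x) = \theta(xg)$,
and we regard $\ZZ G$ as the finitely supported integer-valued functions.
The idea is to reduce modulo $\ZZ$ and then exponentiate.

\begin{proof}[Proof of \Cref{converse}]
  Let $\mathbb{T} = \RR/\ZZ$, and write $\|t\|$ for the distance from $t \in \mathbb{T}$ to $0$.
  A square-summable, integer-valued function is finitely supported.
  Reduction modulo $\ZZ$ therefore identifies $\ell^2G/\ZZ G$ with the submodule
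  \[
    \mathcal{T} = \Big\{\theta\colon G \to \mathbb{T} : \sum_{x \in G} \|\theta(x)\|^2 < \infty\Big\}
  \]
  of the module $\mathbb{T}^G$ of all functions from $G$ to $\mathbb{T}$.
  In view of the exact sequence
  \[
    H^1(G;\mathcal{T}) \to H^2(G;\ZZ G) \to H^2(G;\ell^2G),
  \]
  it is enough to show that $H^1(G;\mathcal{T}) = 0$.

  Let $b\colon G \to \mathcal{T}$ be a cocycle.
  The module $\mathbb{T}^G$ is coinduced from the trivial group,
  so $b(g) = g\theta - \theta$ for some $\theta \in \mathbb{T}^G$.
  Since $b(s) \in \mathcal{T}$ for each generator $s$,
  the real and imaginary parts of $e^{2\pi i\theta}$ are Dirichlet functions.
  Since $G$ is nonamenable and $\bone(G) = 0$,
  there is a complex number $z$ such that $e^{2\pi i\theta} - z$ is square summable.
  As $G$ is infinite, we have $z = e^{2\pi i t}$ for some $t \in \mathbb{T}$.
  Then $\theta - t \in \mathcal{T}$, and $b$ is the coboundary of $\theta - t$.
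\end{proof}

\begin{proof}[Proof of \Cref{spectrum}]
  Let $G = \pi_1(K)$, and suppose that all three Laplacians are invertible.
  Then the unreduced cohomology $H^*(K;\ell^2G)$ vanishes.
  Invertibility in degree zero implies that $G$ is nonamenable.
  We have $H^1(G;\ell^2G) = H^1(K;\ell^2G) = 0$, so $\bone(G) = 0$.
  Invertibility in degree two implies that there are no nonzero square-summable $2$-cycles.
  In particular $H_2(\widetilde K;\ZZ) = 0$, so $K$ is aspherical and $H^2(G;\ell^2G) = 0$.

  By \Cref{converse}, we have $H^2(G;\ZZ G) = 0$.
  The cohomological dimension of a group of type $FP$
  is the largest $n$ with $H^n(G;\ZZ G) \ne 0$~\cite[VIII.6.7]{Brown},
  so $G$ has cohomological dimension at most one.
  By Stallings' theorem~\cite{Stallings}, $G$ is free.
  But a nonamenable free group has positive first $\ell^2$-Betti number, a contradiction.
\end{proof}

The proof of \Cref{typical} uses little about the geometry of $G$.
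Hyperbolicity is essential to \Cref{capacity} and \Cref{citedfacts}.
We close with the case of \Cref{mainquestion} that seems closest to these methods.

\begin{question}
  Let $G$ be a one-ended CAT(0) group with $H^2(G;\ZZ G) = 0$,
  such as the fundamental group of a closed, nonpositively curved manifold
  of dimension at least three.
  Is $\bone(G) = 0$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Agol}
Ian Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013), 1045--1087.
With an appendix by Agol, Daniel Groves and Jason Manning.

\bibitem{Anderson}
Michael T. Anderson, \emph{$L^2$ harmonic forms and a conjecture of Dodziuk--Singer},
Bull. Amer. Math. Soc. (N.S.) \textbf{13} (1985), 163--165.

\bibitem{Atiyah}
Michael F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras},
Ast\'erisque \textbf{32--33} (1976), 43--72.

\bibitem{BekkaValette}
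Mohammed E. B. Bekka and Alain Valette,
\emph{Group cohomology, harmonic functions and the first $L^2$-Betti number},
Potential Anal. \textbf{6} (1997), 313--326.

\bibitem{BestvinaMess}
Mladen Bestvina and Geoffrey Mess, \emph{The boundary of negatively curved groups},
J. Amer. Math. Soc. \textbf{4} (1991), 469--481.

\bibitem{BieriEckmann}
Robert Bieri and Beno Eckmann,
\emph{Groups with homological duality generalizing Poincar\'e duality},
Invent. Math. \textbf{20} (1973), 103--124.

\bibitem{BourdonKleiner}
Marc Bourdon and Bruce Kleiner,
\emph{Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces},
Groups Geom. Dyn. \textbf{9} (2015), 435--478.

\bibitem{BourdonPajot}
Marc Bourdon and Herv\'e Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov},
J. Reine Angew. Math. \textbf{558} (2003), 85--108.

\bibitem{BowditchCut}
Brian H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups},
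Acta Math. \textbf{180} (1998), 145--186.

\bibitem{BowditchTreelike}
Brian H. Bowditch, \emph{Treelike structures arising from continua and convergence groups},
Mem. Amer. Math. Soc. \textbf{139} (1999), no.~662.

\bibitem{BridsonHaefliger}
Martin R. Bridson and Andr\'e Haefliger, \emph{Metric spaces of non-positive curvature},
Grundlehren Math. Wiss., vol. 319, Springer, 1999.

\bibitem{Brown}
Kenneth S. Brown, \emph{Cohomology of groups},
Graduate Texts in Mathematics, vol.~87, Springer, 1982.

\bibitem{Cannon}
James W. Cannon, \emph{The combinatorial Riemann mapping theorem},
Acta Math. \textbf{173} (1994), 155--234.

\bibitem{Chern}
Shiing-Shen Chern, \emph{On curvature and characteristic classes of a Riemann manifold},
Abh. Math. Sem. Univ. Hamburg \textbf{20} (1955), 117--126.

\bibitem{DavisOkun}
Michael W. Davis and Boris Okun,
\emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups},
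Geom. Topol. \textbf{5} (2001), 7--74.

\bibitem{Dodziuk}
J\'ozef Dodziuk, \emph{$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds},
Proc. Amer. Math. Soc. \textbf{77} (1979), 395--400.

\bibitem{DonnellyXavier}
Harold Donnelly and Frederico Xavier,
\emph{On the differential form spectrum of negatively curved Riemannian manifolds},
Amer. J. Math. \textbf{106} (1984), 169--185.

\bibitem{FarberWeinberger}
Michael Farber and Shmuel Weinberger, \emph{On the zero-in-the-spectrum conjecture},
Ann. of Math. (2) \textbf{154} (2001), 139--154.

\bibitem{Geoghegan}
Ross Geoghegan, \emph{Topological methods in group theory},
Graduate Texts in Mathematics, vol. 243, Springer, 2008.

\bibitem{GromovKaehler}
Mikhail Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory},
J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem{JostXin}
J\"urgen Jost and Yuanlong Xin, \emph{Vanishing theorems for $L^2$-cohomology groups},
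J. Reine Angew. Math. \textbf{525} (2000), 95--112.

\bibitem{Kielak}
Dawid Kielak, \emph{Residually finite rationally solvable groups and virtual fibring},
J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem{Levitt}
Gilbert Levitt, \emph{Non-nesting actions on real trees},
Bull. London Math. Soc. \textbf{30} (1998), 46--54.

\bibitem{Lott}
John Lott, \emph{The zero-in-the-spectrum question},
Enseign. Math. (2) \textbf{42} (1996), 341--376.

\bibitem{LottLueck}
John Lott and Wolfgang L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds},
Invent. Math. \textbf{120} (1995), 15--60.

\bibitem{Lueck}
Wolfgang L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory},
Ergeb. Math. Grenzgeb. (3), vol.~44, Springer, 2002.

\bibitem{LueckSchick}
Wolfgang L\"uck and Thomas Schick,
\emph{Various $L^2$-signatures and a topological $L^2$-signature theorem},
High-dimensional manifold topology, World Scientific, 2003, pp.~362--399.

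\bibitem{Lyman}
Rylee Alanza Lyman,
\emph{One-endedness of outer automorphism groups of free products of finite and cyclic groups},
arXiv:2305.04986, 2023.

\bibitem{Mihalik}
Michael Mihalik,
\emph{A manual for ends, semistability and simple connectivity at infinity for groups and spaces},
arXiv:2507.17060, 2025.

\bibitem{Nadler}
Sam B. Nadler, Jr., \emph{Continuum theory: an introduction}, Marcel Dekker, 1992.

\bibitem{OkunSchreve}
Boris Okun and Kevin Schreve, \emph{The $L^2$-(co)homology of groups with hierarchies},
Algebr. Geom. Topol. \textbf{16} (2016), 2549--2569.

\bibitem{Stallings}
John R. Stallings, \emph{On torsion-free groups with infinitely many ends},
Ann. of Math. (2) \textbf{88} (1968), 312--334.

\bibitem{Swarup}
Gadde A. Swarup, \emph{On the cut point conjecture},
Electron. Res. Announc. Amer. Math. Soc. \textbf{2} (1996), 98--100.

\end{thebibliography}
\end{document}
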